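\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\String}{\mathrm{String}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
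\newcommand{\six}{\langle 6\rangle}

\begin{document}

\title{String manifolds as cycles for topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to the $576$-fold periodicity, every class in the $\TMF$-homology of a space is the fundamental class of a closed string manifold mapping to that space. For a finite complex, the classes obtained from flat string structures are exactly the torsion classes. The main step is the construction of a unital section of the $K(2)$-local string orientation at the primes $2$ and $3$. The Conner--Floyd map for $\TMF$ is therefore surjective. We show that it fails to be injective at both primes.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{string orientation} is the map of $E_\infty$-ring spectra
\begin{equation}\label{eq:sigma}
\sigma\colon M\String\to \TMF
\end{equation}
by which Ando, Hopkins and Rezk refine the Witten genus~\cite{AHR}. Let $W$ be a closed $n$-manifold with a string structure on its stable normal bundle. Through~\eqref{eq:sigma}, a map $f\colon W\to X$ determines a class $[W,f]\in\TMF_n(X)$. Unlike bordism, $\TMF$ is periodic, and we fix a unit $\Delta^{24}\in\pi_{576}\TMF$ lifting the modular form of that name. Steenrod's realization problem then takes the following form.

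\begin{defn}\label{defn:geometric}
A class $z\in \TMF_n(X)$ is \emph{geometric} if for all sufficiently large~$k$ the class $\Delta^{24k}z$ lies in the image of $\sigma\colon M\String_{n+576k}(X)\to\TMF_{n+576k}(X)$.
\end{defn}

When $X$ is a point, every class is geometric by a theorem announced by Hopkins and Mahowald~\cite{HopkinsICM} and proved by Devalapurkar~\cite{Dev}. That proof uses the detailed structure of the coefficient ring. Our first result removes the restriction on $X$, and its proof uses no such computation.

\begin{thm}[Theorem~\ref{thm:main}]\label{thmA}
For every space or spectrum $X$, every class in $\TMF_*(X)$ is geometric.
\end{thm}

The content of Theorem~\ref{thmA} is at the primes $2$ and $3$, and above all at the supersingular elliptic curves. There we prove a stronger statement.

\begin{thm}[Theorem~\ref{thm:split}]\label{thmB}
At $p=2$ and $p=3$, the composite
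\[
L_{K(2)}MU\six\to L_{K(2)}M\String\xrightarrow{\ \sigma\ } L_{K(2)}\TMF
\]
admits a section as a map of spectra, and the section can be chosen to preserve the unit. In particular, $L_{K(2)}\TMF$ is a wedge summand of $L_{K(2)}M\String$.
\end{thm}

Berwick-Evans, Cliff, Murray, Nakade and Phillips~\cite{BCMNP} introduce flat string structures as an explicit testing ground for string geometry and its relation to $\TMF$. Theorem~\ref{thmA} lets us say exactly how much of $\TMF$ these structures reach.

\begin{thm}[Theorem~\ref{thm:flat}]\label{thmC}
Let $X$ be a finite complex. A class $z\in\TMF_*(X)$ is torsion if and only if, for all sufficiently large $k$, we have $\Delta^{24k}z=[W,f]$ for a closed manifold $W$ whose string structure is flat.
\end{thm}

\begin{rmk}
By Theorem~\ref{thmA}, the Conner--Floyd map
\begin{equation}\label{eq:CF}
M\String_*(X)\otimes_{M\String_*}\TMF_*\to\TMF_*(X)
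\end{equation}
is always surjective. It is not always injective, either at $2$ or at $3$; see Proposition~\ref{prop:CF}. So string manifolds supply all the cycles of $\TMF$, but the coefficient ring does not supply all the relations.
\end{rmk}

\subsection{Splittings of bordism theories}
Conner and Floyd recovered complex K-theory from complex bordism~\cite{CF}, and Hopkins and Hovey recovered real K-theory from spin bordism~\cite{HH}; see also Kreck and Stolz~\cite{KS}. The real case rests on the $2$-local splitting of $M\Spin$ due to Anderson, Brown and Peterson~\cite{ABP}. Finding an analog of this splitting for $M\String$ is a long-standing problem.

With $6$ inverted, $M\String$ is complex orientable; Hovey describes it in~\cite{Hovey}. Laures treats the $K(1)$-local situation at $2$ in~\cite{Laures}. At height two, the splittings that we know of all require smashing with an auxiliary spectrum. Hovey and Ravenel use a finite complex~\cite{HR}, and Laures and Schuster use a spectrum related to the Thom spectrum over $\Omega SU(4)$~\cite{LS}. Closest to Theorem~\ref{thmB} is work of Tokic~\cite{Tokic}, who obtains a unital section of $\sigma$ at $p=2$ after tensoring with a finite Galois extension of the $K(2)$-local sphere. Devalapurkar has shown that a $2$-local splitting of the connective orientation would follow from several conjectures~\cite{Dev2}. We do not settle the connective problem.

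\subsection{String manifolds and field theories}
Let $B$ be a closed manifold, and apply Theorem~\ref{thmA} to its Spanier--Whitehead dual. Up to periodicity, every class in $\TMF^*(B)$ is then the pushforward $f_!(1)$ along a string-oriented map $f\colon W\to B$ of closed manifolds. In the Stolz--Teichner program~\cite{ST04}, such pushforwards should come from families of supersymmetric sigma models. Granting that picture, these families and the periodicity already account for every $\TMF$-class. A complete geometric model also needs a description of the relations among cycles, which we do not provide.

\subsection{Outline and conventions}
Section~\ref{sec:review} collects background. In \S\ref{sec:cubical} we show that any cubical structure on a formal group has Weierstrass coordinates. It follows that the Morava stabilizer group acts on cubical structures with finite stabilizers. In \S\ref{sec:section} we write $L_{K(2)}\TMF$ as a colimit of finite \'etale extensions of the sphere, lift the diagonal idempotent of each one to bordism, and take traces. This proves Theorem~\ref{thmB}. In \S\ref{sec:cycles} we bound the $p$-torsion and the $v_1$-torsion in the fiber of $\sigma$, which reduces Theorem~\ref{thmA} to Theorem~\ref{thmB}. Flat string structures are the subject of \S\ref{sec:flat}.

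We abbreviate
\[
U=MU\six,\qquad M=M\String,\qquad T=\TMF,
\]
and also write $\sigma$ for the composite $U\to M\to T$. When a prime $p$ has been fixed, all spectra are $p$-local. A spectrum is \emph{even} if its odd homotopy groups vanish, and a finite spectrum is \emph{torsion} if it is rationally trivial. The cofiber of a self-map $v$ of $X$ is denoted $X/v$.

\section{Review of the string orientation}\label{sec:review}

This section records the known results used in the body of the paper. A few more are stated in Appendix~\ref{sec:app}.

\subsection{Cubical structures}
Let $F$ be a formal group with coordinate $t$ over a ring~$A$. By a \emph{cocycle} we mean a symmetric series $f\in A[[t,u,v]]$ that equals $1$ when any variable vanishes and is a multiplicative $2$-cocycle on $F$ in any two of its variables. A \emph{cubical structure} on $F$ is an expression
\begin{equation}\label{eq:cubical}
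s=f(t,u,v)\,\frac{(t+_Fu)(t+_Fv)(u+_Fv)}{t\,u\,v\,(t+_Fu+_Fv)}\;dt|_0
\end{equation}
with $f$ a cocycle. We view $s$ as a meromorphic function on $F^3$ with values in the cotangent line at the origin, so that the notion does not depend on~$t$. The formal group of an elliptic curve $C$ has a canonical cubical structure. It is the one that extends to a meromorphic function on $C^3$ with the divisor displayed in~\eqref{eq:cubical}.

\begin{thm}[\cite{AHS}]\label{thm:AHS}
The integral homology of $BU\six$ is free, even and of finite type. For an even periodic ring spectrum $E$, the scheme $\Spec E_0U$ is naturally the scheme of cubical structures on the formal group of $E$. The group scheme $\Spec E_0BU\six$ is that of cocycles, by restriction along the virtual bundle $\prod_{i=1}^3(1-L_i)$ on $(\CP^\infty)^3$.
\end{thm}

The ring $MU_*T$ is even and flat over $MU_*$, and it classifies elliptic curves with a coordinate on the formal group~\cite{Mathew}. The map $\sigma\colon MU_*U\to MU_*T$ classifies the canonical cubical structure. Indeed, the target is torsion-free, and both $\sigma$ and the canonical structure induce the Witten genus~\cite{AHR,AHS}.

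\subsection{Height two}\label{sec:htwo}
Let $p\in\{2,3\}$ and $\kappa=\F_{p^2}$. Let $C$ be the supersingular curve over $\kappa$ given by $y^2+y=x^3$ or $y^2=x^3-x$, respectively. Let $E$ be the Lubin--Tate spectrum of $\widehat C$. Thus $E_0=W(\kappa)[[u_1]]$, with maximal ideal $\fm=(p,u_1)$. Write
\[
\G=\Aut(\widehat C)\rtimes \mathrm{Gal}(\kappa/\F_p),\qquad G=\Aut(C)\rtimes\mathrm{Gal}(\kappa/\F_p).
\]
In the following facts, $\otimes$ is the $K(2)$-local smash product. See \cite{DH,Rognes,MathewGalois} for (E1), \cite{DH,DFHH} for (E2), and \cite{BH,MathewGalois} for (E3).

\begin{enumerate}
\item[(E1)] There is a contravariant functor $S\mapsto\cO(S)$ from finite continuous $\G$-sets to $K(2)$-local $E_\infty$-rings, with $\cO(\G/H)=E^{hH}$ and $\pi_*(E\otimes\cO(S))=\Map(S,E_*)$. It takes the point to the unit, disjoint unions to products, and fiber products to relative tensor products. For any $S'\to S$, the algebra $\cO(S')$ is a dualizable $\cO(S)$-module.
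\item[(E2)] If $N_1\supset N_2\supset\cdots$ are open normal subgroups of $\G$ with trivial intersection, then $L_{K(2)}T=E^{hG}$ is the $K(2)$-local colimit of the rings $\cO(\G/N_iG)$. In particular, $E_0T/\fm$ is the ring of continuous functions $\G/G\to\kappa$.
\item[(E3)] The $K(2)$-local $E$-based Adams spectral sequence of any spectrum $Y$ converges and has a horizontal vanishing line on a finite page. If $\pi_*(E\otimes Y)$ is a completed free $E_*$-module, its $E_2$-term is $H^*_c(\G;\pi_*(E\otimes Y))$.
\end{enumerate}
Throughout, $E_*Y$ means the uncompleted homology $\pi_*(E\wedge Y)$.

We will use that every finite $p$-subgroup of $\Aut(\widehat C)$ is conjugate in $\G$ to a subgroup of $G$. To see this, recall that $\Aut(\widehat C)$ is the unit group of the maximal order in the quaternion division algebra over $\Q_p$. Its finite $p$-subgroups are isomorphic to subgroups of $Q_8$ for $p=2$ and of $\Z/3$ for $p=3$, and these groups occur in $\Aut(C)$. Now apply the Skolem--Noether theorem, noting that the Galois generator acts as conjugation by a uniformizer.

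\subsection{Height one}\label{sec:hone}
The space $K(\Z,3)$ is $K(1)$-acyclic~\cite{RW}, so $L_{K(1)}M\simeq L_{K(1)}M\Spin$. At $p=3$ this ring is complex orientable. At $p=2$, the splitting of~\cite{ABP} shows that it is the $2$-completion of a wedge of unshifted copies of $KO$, and that its unit extends to a map $KO\to L_{K(1)}M$.

A torsion finite spectrum $X$ has a $v_1$-self map $v$, which is nilpotent if $K(1)_*X=0$~\cite{HS}. By the telescope theorem at height one~\cite{Bousfield}, for every spectrum $Y$ we have
\begin{equation}\label{eq:telescope}
\pi_*(L_{K(1)}Y\wedge X)=v^{-1}Y_*X.
\end{equation}

\section{Cubical structures and Weierstrass coordinates}\label{sec:cubical}

In this section we attach Weierstrass coordinates to an arbitrary cubical structure and deduce several finiteness properties of $U$. The construction is an integral form of the classical formula for $\wp$ as a second logarithmic derivative of the Weierstrass sigma function.

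\subsection{The coordinates}
Given a cubical structure~\eqref{eq:cubical}, put
\[
\phi=f(t,u,v)\,\frac{(t+_Fu)(t+_Fv)}{t\,(t+_Fu+_Fv)}\in A((t))[[u,v]].
\]
Let $V(s)\subset A((t))$ be the $A$-span of the coefficients in $\phi$ of the monomials $u^iv^j$ with $i+j\le3$.

\begin{lem}\label{lem:V}
The module $V(s)$ of meromorphic functions on $F$ does not depend on the coordinate. It has a basis $1,x,y$ with $x=t^{-2}+\cdots$ and $y=-t^{-3}+\cdots$. If $s$ is the canonical structure of an elliptic curve, then $x$ and $y$ are Weierstrass coordinates on that curve.
\end{lem}

\begin{proof}
A change of coordinate multiplies the function $\phi$ by a unit of $A[[u,v]]$ and preserves the ideal $(u,v)^4$. Hence it preserves $V(s)$. The series $\phi$ is symmetric in $u$ and $v$, and equals $1$ when either vanishes. So
\[
\phi\equiv 1+x\,uv+y\,(u^2v+uv^2)\mod (u,v)^4 .
\]
The part of $\phi$ of lowest total degree in $t,u,v$ is
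\begin{equation}\label{eq:additive}
\frac{(t+u)(t+v)}{t(t+u+v)}=1+t^{-2}uv-t^{-3}(u^2v+uv^2)+\cdots,
\end{equation}
which gives the leading terms of $x$ and $y$. For the canonical structure of an elliptic curve, $\phi$ is regular when the first variable lies on the complement of the zero section and the other two are formal. So $x$ and $y$ are regular on that complement, and they have poles of orders $2$ and $3$ along the zero section.
\end{proof}

\begin{cor}\label{cor:finite}
Over a field of characteristic $p$, a strict automorphism $g$ of $F$ that preserves a cubical structure satisfies $g^{p^2}=1$.
\end{cor}

\begin{proof}
The filtration by pole order shows that $g$ acts unipotently on the three-dimensional space $V(s)$. Hence $g^{p^2}$ fixes $x$ and $y$, and so it fixes the coordinate~$-x/y$.
\end{proof}

\begin{cor}\label{cor:image}
The image $A'$ of $\sigma\colon MU_*U\to MU_*T$ contains $\Delta$, and $A'[\Delta^{-1}]=MU_*T$.
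\end{cor}

\begin{proof}
By Lemma~\ref{lem:V}, the universal curve over $MU_*T$ has Weierstrass coordinates $x,y\in A'((t))$. Comparing the coefficients of $t^{-5},t^{-4},t^{-3},t^{-2},t^0$ in its Weierstrass equation shows in turn that $a_1,a_2,a_3,a_4,a_6\in A'$. Also, $t$ is a power series in $-x/y$ with coefficients in $A'$. So the curve and its coordinate are defined over $A'[\Delta^{-1}]$, and the identity map of $MU_*T$ factors through this subring.
\end{proof}

\subsection{Nilpotence}
Fix a prime $p$. Let $P_*=H_*(BP;\F_p)=\F_p[\xi_1,\xi_2,\dots]$, so that $\Spec P_*$ is the group of strict automorphisms $t+\sum\xi_it^{p^i}$ of the additive formal group. Define a quotient Hopf algebra $D_*$ of $P_*$ to be
\[
\F_2[\xi_1,\xi_2]/(\xi_1^4,\xi_2^2)\quad(p=2),\qquad \F_3[\xi_1]/(\xi_1^3)\quad(p=3),\qquad \F_p\quad(p\ge5).
\]
There is a finite spectrum $Z$ with even cells such that $H_*(Z;\F_p)\cong D_*$ as $D_*$-comodules; see~\cite{Mathew}. It has $8$, $3$ or $1$ cells, respectively. Let $\cZ=Z\wedge DZ$ be its endomorphism ring. The next result is essentially due to Hovey and Ravenel~\cite{HR}. We include a proof from Lemma~\ref{lem:V}.

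\begin{prop}\label{prop:nilpotent}
The ring spectrum $U\wedge\cZ$ is even. For $U$-modules $L$, the map $L\wedge \cZ\to MU\wedge L\wedge\cZ$ has a natural $U$-linear retraction. The same holds for $U[1/6]$, with the sphere in place of $\cZ$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:AHS}, $\Spec H_*(U;\F_p)$ is the scheme of cubical structures on the additive group, with its natural action of $\Spec P_*$. Let $H$ be the stabilizer of the point $f=1$. By~\eqref{eq:additive}, a point $g=t+\sum\xi_it^{p^i}$ of $H$ preserves the span $V$ of $1,t^{-2},t^{-3}$. We check that $H\subset\Spec D_*$.

If $p=2$, the condition $1/g^2\in V$ forces $\xi_1^4=0$ and $\xi_i^2=0$ for $i\geq 2$. Then $1/g^3=g/t^4$, which lies in $V$ only if $\xi_i=0$ for $i\ge3$. If $p=3$, the condition $1/g^3\in V$ forces $\xi_i^3=0$ for all $i$. Then $1/g^2=g/t^3$, which lies in $V$ only if $\xi_i=0$ for $i\ge2$. If $p\ge5$, the condition $1/g^2\in V$ forces $g=t$.

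Let $J$ be the kernel of the orbit map $H_*U\to P_*$. The image of this map is a connected comodule subalgebra of $P_*$, so $P_*$ is free over it~\cite{MM}. Hence $\Spec(H_*U/J)$ is the homogeneous space $(\Spec P_*)/H$. By faithfully flat descent, each comodule $J^n/J^{n+1}$ is coinduced from $H$. Since $H_*Z$ is cofree over $H$, the comodule $J^n/J^{n+1}\otimes H_*\cZ$ is a sum of even shifts of $P_*$. The $J$-adic filtration is finite in each degree, and the Adams $E_2$-term of $BP$ lies in even stems. So the same is true for $U\wedge\cZ$, which is therefore even.

There is now no obstruction to extending the unit of $U\wedge\cZ$ over the even cells of $MU$. Multiplying by such an extension gives the retraction for $L=U$, and smashing over $U$ with $L$ gives it in general. Taking all $p\ge5$ together shows that $U[1/6]$ is even, and the same argument applies.
\end{proof}

The $p$-local sphere lies in the thick subcategory generated by $\cZ$~\cite{HS}. So by Proposition~\ref{prop:nilpotent}, the Adams--Novikov spectral sequence of any $U$-module has a horizontal vanishing line on a finite page~\cite{MathewGalois}.

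\begin{rmk}\label{rmk:Fiso}
Suppose that a multiplicative spectral sequence converging to the homotopy of a commutative ring spectrum has such a vanishing line. Then the kernel of its edge homomorphism is nilpotent. Suppose also that the groups in positive filtration are $p$-power torsion. By the Leibniz rule, for each even class $a$ on the zero line, some power $a^{p^n}$ is then a permanent cycle.
\end{rmk}

\subsection{Lifting the discriminant}
We need a lift of a power of $\Delta$ that vanishes at all heights above two. Let $\mathfrak i=(p,v_1,v_2)\subset MU_*$.

\begin{prop}\label{prop:w}
There are $m\ge1$ and $w\in\pi_{576m}U$ such that $\sigma(w)=\Delta^{24m}$ and the Hurewicz image of $w$ lies in $\mathfrak i\cdot MU_*U$.
\end{prop}

\begin{proof}
Put $A=MU_*U$, and let $L$ be an $A$-module in $MU_*MU$-comodules. By Proposition~\ref{prop:nilpotent}, $L\otimes_{MU_*}MU_*\cZ$ is a retract of an extended comodule, so its higher $\Ext$ groups vanish. Hence the surjection $\mathfrak iA\otimes MU_*\cZ\to\mathfrak iA'\otimes MU_*\cZ$ is surjective on primitives.

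Elliptic curves have height at most two, so $\mathfrak i$ generates the unit ideal of $MU_*T$. By Corollary~\ref{cor:image}, $\Delta^{24k}\in\mathfrak iA'$ for some $k\geq 1$. Lift $\Delta^{24k}\otimes\mathrm{id}$ to a primitive of $\mathfrak iA\otimes MU_*\cZ$. The lift is a comodule endomorphism of the free $A$-module $A\otimes MU_*Z$, with matrix entries in $\mathfrak iA$. Its determinant is a primitive of $\mathfrak iA$ that maps to a power of $\Delta^{24}$.

By Remark~\ref{rmk:Fiso}, a power of this determinant is the Hurewicz image of some $w\in\pi_*U$. Then $\sigma(w)$ differs from a power of $\Delta^{24}$ by a nilpotent $p$-power torsion element. The difference disappears when we replace $w$ by $w^{p^n}$ for large $n$.
\end{proof}

\section{A section at the supersingular point}\label{sec:section}

In this section $p\in\{2,3\}$, all spectra are implicitly $K(2)$-localized, and $\otimes$ is the $K(2)$-local smash product. For a finite continuous $\G$-set $S$, put $U(S)=U\otimes\cO(S)$.

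\subsection{Lifting invariant functions}
Let $\sA=\pi_0(E\otimes U)$ and $\bar\sA=\sA/\fm$. By Theorem~\ref{thm:AHS}, $\sA$ is a completed free $E_0$-module, and $Y=\Spec\bar\sA$ is the scheme of cubical structures on $\widehat C$. A \emph{geometric point} of $Y$ will mean a ring homomorphism from $\bar\sA$ to an algebraically closed field. Its stabilizer in $\G$ acts trivially on $\kappa$, and so consists of automorphisms of $\widehat C$ preserving the corresponding cubical structure.

Fix a torsion-free open normal subgroup $N\subset\G$ consisting of strict automorphisms. By Corollary~\ref{cor:finite}, $N$ acts freely on geometric points of $Y$. In particular, their stabilizers in $\G$ are finite.

We will use two standard facts about a profinite group acting continuously on a discrete ring. The ring is integral over its invariants, and two geometric points agree on the invariants exactly when they lie in the same orbit.

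\begin{lem}\label{lem:acyclic}
Let $L$ be an $\fm$-adically complete $\sA$-module with a semilinear $N$-action such that each $L/\fm^iL$ is discrete. Then $H^s_c(N;L)=0$ for $s>0$.
\end{lem}

\begin{proof}
First suppose that $\fm L=0$. For an open normal subgroup $N'\subset N$, the finite group $N/N'$ acts freely on the geometric points of $\Spec\bar\sA^{N'}$. So $\bar\sA^{N'}$ is a Galois extension of $\bar\sA^N$ and contains an element of trace $1$. Hence $H^s(N/N';L^{N'})=0$ for $s>0$, and we pass to the colimit over $N'$. In general, induction shows that each $L/\fm^iL$ is acyclic and that the tower of invariants has surjective transition maps. The claim follows on passing to the limit.
\end{proof}

We have $\pi_0(E\otimes U(S))=\Map(S,\sA)$, with $\G$ acting by conjugation. Denote the Hurewicz map and its reduction by
\[
h\colon\pi_0U(S)\to\Map(S,\sA)^{\G},\qquad \bar h\colon\pi_0U(S)\to\Map(S,\bar\sA)^{\G}.
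\]
The second target is the ring of invariant functions on $Y\times S$.

\begin{lem}\label{lem:lift}
Every element of the target of $h$ has a $p^n$th power in the image of $h$ for some $n$, and likewise for $\bar h$. If $\bar h(a)$ is a unit, then $a$ is a unit.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:acyclic}, the groups of positive filtration in the spectral sequence (E3) for $U(S)$ are killed by $d=|\G/N|$. So Remark~\ref{rmk:Fiso} gives the statement about~$h$.

Let $\bar b\in\Map(S,\bar\sA)^\G$. By Lemma~\ref{lem:acyclic} it lifts to an $N$-invariant $b\in\Map(S,\sA)$. Let $q$ be the largest power of $p$ dividing $d$. The $q$th elementary symmetric function of the $d$ translates of $b$ is $\G$-invariant and reduces to $\binom dq\bar b^{\,q}$. The binomial coefficient is prime to $p$, so the statement about $\bar h$ follows from that about $h$.

If $\bar h(a)$ is a unit, then multiplication by $a$ is an isomorphism on the $E/\fm$-homology of $U(S)$. It is therefore an equivalence.
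\end{proof}

\subsection{Traces}
For a map $S'\to S$, the dualizable $U(S)$-algebra $U(S')$ has a $U(S)$-linear trace map $\tr\colon U(S')\to U(S)$. Traces commute with base change. So after tensoring with $E$, this map is summation over the fibers of $S'\to S$.

\begin{prop}\label{prop:retract}
Suppose that $S'\to S$ is surjective on $P$-fixed points for every finite $p$-subgroup $P\subset\Aut(\widehat C)$. Then $U(S)\to U(S')$ has a $U(S)$-linear retraction.
\end{prop}

\begin{proof}
Let $(y,s)$ be a geometric point of $Y\times S$ with values in a field $\Omega$, and let $H$ be its finite stabilizer. For $s'\in S'$ over $s$, let $\varepsilon_{s'}\colon\pi_0U(S')\to\Omega$ be the ring homomorphism $a\mapsto\bar h(a)(y,s')$. By Lemma~\ref{lem:lift}, we have $\varepsilon_{s'}=\varepsilon_{s''}$ exactly when $(y,s')$ and $(y,s'')$ lie in one $\G$-orbit, that is, when $s''\in Hs'$.

By hypothesis some $s'$ over $s$ is fixed by a Sylow $p$-subgroup of $H$. In the sum $\sum_{s''\mapsto s}\varepsilon_{s''}$, the homomorphism $\varepsilon_{s'}$ then occurs with multiplicity prime to $p$. Distinct ring homomorphisms to a field are linearly independent, so the sum is nonzero. In other words, there is an $a\in\pi_0U(S')$ with $\bar h(\tr a)(y,s)\neq0$.

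Thus $\bar h(\tr\pi_0U(S'))$, which is an ideal in the image of $\bar h$, generates the unit ideal of $\Map(S,\bar\sA)$. The latter ring is integral over the image of $\bar h$ by Lemma~\ref{lem:lift}. By lying over, there is an $a$ with $\bar h(\tr a)=1$. Then $\tr a$ is a unit, and $(\tr a)^{-1}\tr(a\cdot-)$ is a retraction.
\end{proof}

Choose subgroups $N_i$ as in (E2). Put $S_i=\G/N_iG$, and let $\iota_i\colon\cO(S_i)\to T$ be the canonical map.

\begin{cor}\label{cor:ML}
For every $K(2)$-local $U$-module $L$, the tower of groups $[\cO(S_i),L]$ satisfies the Mittag-Leffler condition.
\end{cor}

\begin{proof}
Fix $i$. There are finitely many conjugacy classes of finite $p$-subgroups $P$, and $S_i$ is finite. So there is a $j\ge i$ such that $S_j^P$ and $S_l^P$ have the same image in $S_i$ for all $l\ge j$ and all $P$. Proposition~\ref{prop:retract} then applies to $S_j\times_{S_i}S_l\to S_j$. We obtain a composite
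\[
U(S_l)\to U(S_j\times_{S_i}S_l)\to U(S_j)
\]
of $U$-module maps under $U(S_i)$. Now $[\cO(S),L]$ is the group of homotopy classes of $U$-module maps $U(S)\to L$. Hence an element at level $i$ that extends to level $j$ also extends to level $l$.
\end{proof}

\subsection{Constructing the section}

\begin{lem}\label{lem:partial}
Each map $\iota_i\colon\cO(S_i)\to T$ lifts along $\sigma\colon U\to T$.
\end{lem}

\begin{proof}
Write $S=S_i$. The diagonal is a summand of the $\G$-set $S\times S$. So the multiplication map $T\otimes\cO(S)\to T$ is projection onto the factor defined by an idempotent $e\in\pi_0(T\otimes\cO(S))$. We claim that $e=\sigma(a)$ for some $a\in\pi_0U(S)$.

Every unit of $E_0T/\fm$ has finite order by (E2). So Corollary~\ref{cor:image} shows that $\sA\to\pi_0(E\otimes T)$ is surjective modulo $\fm$. Both sides are completed free modules, so the map is split surjective over $E_0$. By Lemma~\ref{lem:acyclic}, applied to the kernel of $\Map(S,\sA)\to\Map(S,\pi_0(E\otimes T))$, the Hurewicz image of $e$ has an $N$-invariant lift. The product of the $\G/N$-translates of this lift is a $\G$-invariant lift, because $e$ is idempotent. So is any power of this product.

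Lemma~\ref{lem:lift} now gives $b\in\pi_0U(S)$ such that $\sigma(b)-e$ has zero Hurewicz image. By (E3) we have $(\sigma(b)-e)^n=0$ for some $n$. The element $a=1-(1-b^n)^n$ then satisfies $\sigma(a)=e$.

Consider the composite
\[
\cO(S)\to U(S)\xrightarrow{\ a\ }U(S)\xrightarrow{\ \tr\ }U .
\]
By base change, following it by $\sigma$ gives the restriction to $\cO(S)$ of the map $\tr(e\cdot-)\colon T\otimes\cO(S)\to T$. This map is projection onto the factor $T$, that is, the multiplication. Its restriction to $\cO(S)$ is $\iota_i$.
\end{proof}

\begin{thm}\label{thm:split}
For $p=2$ and $p=3$, the map $\sigma\colon L_{K(2)}U\to L_{K(2)}T$ has a unital section.
\end{thm}

\begin{proof}
Let $\partial\colon T\to L$ be the cofiber of $\sigma$, so that $L$ is a $U$-module. By Lemma~\ref{lem:partial}, $\partial$ vanishes on each $\cO(S_i)$. By (E2) it therefore lies in $\lim^1[\cO(S_i),\Sigma^{-1}L]$, which is zero by Corollary~\ref{cor:ML}. So $\sigma$ has a section $s$.

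Every finite $p$-subgroup of $\Aut(\widehat C)$ has a fixed point on $S_i$, by \S\ref{sec:htwo}. Proposition~\ref{prop:retract}, applied to the map from $S_i$ to a point, shows that evaluation at the unit is a surjection $[\cO(S_i),U]\to\pi_0U$ for every $i$. By Corollary~\ref{cor:ML} the inverse limit also surjects onto $\pi_0U$. Hence there is a map $r\colon T\to U$ with $r(1)=1$. Since $\sigma(1-s(1))=0$, the map $s+(1-s(1))\,r$ is a unital section.
\end{proof}

\section{Geometric cycles for topological modular forms}\label{sec:cycles}

In this section we pass from Theorem~\ref{thm:split} to a statement about actual bordism classes. Until the proof of Theorem~\ref{thm:main}, we fix $p\in\{2,3\}$ and work $p$-locally. With $w$ as in Proposition~\ref{prop:w}, put $R=M[w^{-1}]$ and form the fiber sequence of $R$-modules
\begin{equation}\label{eq:fiber}
I\to R\xrightarrow{\ \sigma\ }T.
\end{equation}
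Our goal is to show that $I_*X\to R_*X$ is injective for every finite spectrum $X$.

\subsection{Detection by Lubin--Tate theory}

\begin{prop}\label{prop:flat}
The $E_*$-module $E_*M$ is even and flat.
\end{prop}

The proof of Proposition~\ref{prop:flat} is given in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:detect}
For every $R$-module $L$, the map $\pi_*(L\wedge\cZ)\to E_*(L\wedge\cZ)$ is injective. Every $R$-module is $E$-local.
\end{lem}

\begin{proof}
The map $MU_*\to E_*MU$ is flat~\cite{Landweber}, and its image on prime spectra is the complement of the vanishing locus of $\mathfrak i$. By the choice of $w$, the ideal $\mathfrak i$ generates the unit ideal of $MU_*R$. So $MU_*R\to E_*(MU\wedge R)$ is faithfully flat, and $MU_*(L\wedge\cZ)$ injects into $E_*(MU\wedge L\wedge\cZ)$. Together with Proposition~\ref{prop:nilpotent}, this proves the first claim.

If $X$ is $E$-acyclic, the first claim gives $R\wedge X\wedge\cZ=0$, and hence $R\wedge X=0$. This proves the second.
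\end{proof}

\begin{lem}\label{lem:Z}
Let $X$ be a finite spectrum with a self-map $v$. The map $I_*(X\wedge\cZ)\to R_*(X\wedge\cZ)$ is injective, and the $v$-power torsion in $I_*(X\wedge\cZ)$ is killed by a single power of $v$.
\end{lem}

\begin{proof}
The map $E_*R\to E_*T$ is surjective by Corollary~\ref{cor:image}. Its source is flat by Proposition~\ref{prop:flat}, and its target is flat as well. So $E_*I$ is flat, and the map
\[
E_*(I\wedge X\wedge\cZ)=E_*I\otimes_{E_*}E_*(X\wedge\cZ)\to E_*R\otimes_{E_*}E_*(X\wedge\cZ)
\]
is injective. The kernels of the powers of $v$ on the noetherian module $E_*(X\wedge\cZ)$ stabilize. By flatness they also stabilize after tensoring with $E_*I$. Both claims now follow from Lemma~\ref{lem:detect}.
\end{proof}

\begin{cor}\label{cor:pbound}
For finite $X$, the kernel of $I_*X\to R_*X\otimes\Q$ is killed by a single power of $p$.
\end{cor}

\begin{proof}
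This holds for $X\wedge\cZ$ by Lemma~\ref{lem:Z} with $v=p$. The composite of the unit and the trace $S^0\to\cZ\to S^0$ is multiplication by $8$ or $3$, so it holds for $X$.
\end{proof}

\subsection{Bounding the $v_1$-torsion}
In this subsection $\otimes$ between spectra is the $K(1)$-local smash product. At $p=2$, call a $K(1)$-local $KO$-module $L$ \emph{free} if it is the $2$-completion of a sum of unshifted copies of $KO$. Equivalently, $\pi_0L$ is torsion-free and $\pi_0L\otimes_\Z\pi_*KO\to\pi_*L$ is an isomorphism. Free modules are closed under products and under $K(1)$-local sequential colimits. The module $KO\otimes KO$ is free, since its homotopy consists of the continuous functions $\Z_2^\times/\{\pm1\}\to\pi_*KO^\wedge_2$.

\begin{lem}\label{lem:KO}
Let $p=2$, and let $\psi\colon L'\to L$ be a map of $K(1)$-local $KO$-modules with $L$ free. If $KU/2\wedge_{KO}\psi$ is injective on homotopy groups, then $\psi$ is split injective.
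\end{lem}

\begin{proof}
The hypothesis shows that $KU/2\wedge_{KO}L'$ is even. So $KU\wedge_{KO}L'$ is even, and $\Lambda'=\pi_0(KU\wedge_{KO}L')$ is torsion-free and $2$-complete. The map from $\Lambda'$ to $\Lambda=\pi_0(KU\wedge_{KO}L)$ is injective modulo $2$, and hence injective. So complex conjugation acts trivially on $\Lambda'$.

The homotopy fixed point spectral sequence for $L'=(KU\wedge_{KO}L')^{hC_2}$ is a module over that for $KO$, and its $E_3$-term is $\Lambda'\otimes_\Z E_3(KO)$. The differential $d_3\colon\Lambda'\to E_3^{3,2}=\Lambda'/2$ vanishes, because it does so for $L$ and $\Lambda'/2$ injects into $\Lambda/2$. Thus the $E_4$-term is $\Lambda'\otimes_\Z E_4(KO)$, which is zero above filtration~$2$. It follows that $L'$ is free with $\pi_0L'=\Lambda'$. Extending a basis of $\Lambda'/2$ to a basis of $\Lambda/2$ exhibits $L'$ as a summand of $L$.
\end{proof}

\begin{prop}\label{prop:vbound}
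Let $X$ be a torsion finite spectrum with $v_1$-self map $v$. The kernel of $I_*X\to v^{-1}R_*X$ is killed by a single power of $v$.
\end{prop}

\begin{proof}
Let $\Pi=\prod_{n\in\mathbb N}I$, and consider the natural map
\[
\varphi\colon L_{K(1)}\Pi\to\prod_{n\in\mathbb N}L_{K(1)}R.
\]
By~\eqref{eq:telescope}, the effect of $\varphi\wedge X$ on homotopy is the map $v^{-1}\prod I_*X\to\prod v^{-1}R_*X$. This map is injective if and only if the kernel in the statement has bounded exponent in each degree. Multiplication by $w$ makes that kernel periodic, so the latter condition is equivalent to the proposition for $X$. It therefore suffices to show that $\varphi$ is split injective. By the same equivalence and Lemma~\ref{lem:Z}, we already know that
\begin{equation}\label{eq:known}
\varphi\wedge X'\wedge\cZ\ \text{ is injective on homotopy for every torsion finite }X'.
\end{equation}
Write $KU$ as a filtered colimit of finite spectra, and note that $KU$ is a retract of $KU\wedge\cZ$. Then~\eqref{eq:known} shows that $\varphi$ is injective on $KU/p$-homology.

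Suppose that $p=3$. By \S\ref{sec:hone}, the module $L_{K(1)}M$ is a retract of $L_{K(1)}M\wedge\cZ$ along the unit of $\cZ$. The same then holds for the $L_{K(1)}M$-module $L_{K(1)}\Pi$. So in this case~\eqref{eq:known} shows directly that $\varphi\wedge X$ is injective on homotopy, which is all that is needed.

Now let $p=2$. By \S\ref{sec:hone}, the module $KO\otimes M$ is free. The degree of $w$ is divisible by $8$, so $KO\otimes R$ is free. Hence $\Phi=\prod_n(KO\otimes R)$ and $KO\otimes\Phi$ are free. The unital map $KO\to L_{K(1)}M$ shows that $L_{K(1)}L\to KO\otimes L$ is split injective for every $M$-module $L$. Taking $L=R$, we see that the composite
\[
\varphi'\colon L_{K(1)}\Pi\xrightarrow{\ \varphi\ }\prod_nL_{K(1)}R\to\Phi
\]
is still injective on $KU/2$-homology. By Lemma~\ref{lem:KO}, the map $KO\otimes\varphi'$ is split injective. Taking $L=\Pi$, we conclude that
\[
L_{K(1)}\Pi\to KO\otimes\Pi\to KO\otimes\Phi
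\]
is split injective. This composite factors through $\varphi$, so $\varphi$ is split injective.
\end{proof}

\subsection{Every class is geometric}

\begin{thm}\label{thm:main}
For every spectrum $X$, every class in $\TMF_*(X)$ is geometric.
\end{thm}

\begin{proof}
We may assume that $X$ is finite. First let $p\in\{2,3\}$, and let $x\in I_*X$ map to zero in $R_*X$. We show in three steps that $x=0$.

Suppose that $X$ has type at least $2$. The spectra in~\eqref{eq:fiber} are $E$-local by Lemma~\ref{lem:detect}, so they become $K(2)$-local after smashing with $X$. The map $U\to T$ factors through $R$. So $R_*X\to T_*X$ is surjective by Theorem~\ref{thm:split}, and $x=0$.

Next suppose that $X$ is torsion, and let $v^b$ kill the kernel in Proposition~\ref{prop:vbound}. By the first step, $x$ maps to zero in $I_*(X/v^b)$. So $x=v^bx'$ for some $x'\in I_*X$. The class $x'$ maps to zero in $v^{-1}R_*X$, and hence $x=v^bx'=0$.

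For general $X$, let $p^a$ kill the kernel in Corollary~\ref{cor:pbound}. By the second step, $x$ maps to zero in $I_*(X/p^a)$. So $x=p^ax'$, where $x'$ maps to zero in $R_*X\otimes\Q$. Hence $x=0$.

Thus $M_*X[w^{-1}]\to T_*X$ is surjective $p$-locally. Given $z\in T_*X$, apply this to $\Delta^{24r}z$ for $0\le r<m$. We find that $\Delta^{24k}z$ lies in the $p$-local image of $M_*X$ for all large $k$.

Now invert $6$. By Corollary~\ref{cor:image}, for all large $k$ the Hurewicz image of $\Delta^{24k}z$ in $MU_*T\otimes_{MU_*}MU_*X$ comes from $MU_*(U\wedge X)$. The natural retraction of Proposition~\ref{prop:nilpotent} then shows that $\Delta^{24k}z$ comes from $U_*X[1/6]$.

So for all large $k$, the class of $\Delta^{24k}z$ in the integral cokernel of $M_*X\to T_*X$ vanishes at every prime. It is therefore zero.
\end{proof}

\subsection{The Conner--Floyd map}

\begin{prop}\label{prop:CF}
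The map~\eqref{eq:CF} is surjective for all $X$. For each of $p=2$ and $p=3$, there is a finite complex $X$ for which it is not $p$-locally injective.
\end{prop}

\begin{proof}
Surjectivity follows from Theorem~\ref{thm:main}. Suppose that the map were $p$-locally injective for all finite complexes. Passing to colimits, we would obtain a ring isomorphism
\begin{equation}\label{eq:false}
E_*M\otimes_{M_*}T_*\cong E_*T.
\end{equation}

Let $\sigma_E$ be the composite $M\to T\to E$, and put $K_*=E_*/\fm$. A series $b\in\widetilde E^0(\CP^\infty)$ extends to an additive characteristic class of complex vector bundles. Evaluating this class on complexifications gives a primitive class $\chi_b\in E^0(B\String)$. With $\epsilon^2=0$, the Thom class $\sigma_E\cdot(1+\epsilon\chi_b)$ is multiplicative. It therefore defines a map of $E_*$-algebras $\alpha_b\colon E_*M\to K_*[\epsilon]$.

Choose $g\in\Aut(C)$ of order $4$ if $p=2$, and of order $3$ if $p=3$. It fixes $\sigma_E$ and acts trivially on $K_*$. So if $b=gc-c$, then $\alpha_b$ and $\alpha_0$ agree on $M_*$. By~\eqref{eq:false}, $\alpha_b$ then factors through $E_*T/\fm$. This $K_*$-algebra is spanned by idempotents, by (E2), so $\alpha_b=\alpha_0$.

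Restrict this equality to $(\CP^\infty)^3$ as in Theorem~\ref{thm:AHS}. It says that the series $\beta=b+[-1]^*b\in\kappa[[t]]$ has vanishing third difference on $\widehat C$. Equivalently, $\beta(t+_Fu)-\beta(t)-\beta(u)$ is additive in each variable. There is no nonzero homomorphism from $\widehat C$ to the additive group over any $\kappa$-algebra, since $[p]$ is an isogeny of $\widehat C$. Applying this twice gives $\beta=0$.

Hence $(1+[-1]^*)(g-1)c\equiv 0$ modulo $\fm$ for every $c$. This contradicts the linear independence of the four distinct automorphisms $\pm1,\pm g$ of $\kappa[[t]]$.
\end{proof}

\section{Flat string structures}\label{sec:flat}

In this section we determine the classes represented by manifolds with flat string structure. Let $n\ge5$. Following~\cite{BCMNP}, the discrete string $2$-group $\String_n^\delta$ is the categorical central extension of the discrete group $\Spin_n^\delta$ classified by the Chern--Simons class in $H^3(B\Spin^\delta_n;\R/\Z)$. The Bockstein of this class is $\frac{p_1}{2}$. So there is a map of fiber sequences
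\begin{equation}\label{eq:flatseq}
\begin{array}{ccccc}
B\String^\delta_n&\to&B\Spin_n^\delta&\to&K(\R/\Z,3)\\
\downarrow&&\downarrow&&\downarrow\\
B\String_n&\to&B\Spin_n&\to&K(\Z,4),
\end{array}
\end{equation}
in which all coefficient groups are discrete.

\begin{defn}
A normal string structure on a manifold $W$ is \emph{flat} if its classifying map $W\to B\String$ lifts to $B\String_n^\delta$ for some $n$. In other words, it is induced by a flat string structure on a flat orthogonal bundle representing the stable normal bundle.
\end{defn}

Let $M_n^\delta\to M_n$ be the map of Thom spectra over the left column of~\eqref{eq:flatseq}, with Thom classes in degree zero. The next lemma adapts a transfer argument of Milnor~\cite{Milnor}.

\begin{lem}\label{lem:transfer}
For every $d\ge1$, the map $M^\delta_n/d\to M_n/d$ has a section.
\end{lem}

\begin{proof}
Let $H\subset\Spin_n$ be the normalizer of a maximal torus. Let $Q\to BH$ be the pullback of $B\String_n$, and let $Q^\delta\to BH^\delta$ be the pullback of $B\String_n^\delta$. The bundle $Q\to B\String_n$ has fiber $\Spin_n/H$, which has Euler characteristic $1$. By the Becker--Gottlieb transfer~\cite{BG}, the induced map of Thom spectra has a section.

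The map $Q^\delta\to Q$ is the composite $Q^\delta\to BH^\delta\times_{BH}Q\to Q$. By~\eqref{eq:flatseq}, the first arrow has homotopy fiber $K(\R,2)$. The second has homotopy fiber $K(\mathfrak t,1)$, where $\mathfrak t$ is the Lie algebra of the torus with the discrete topology. Both fibers are acyclic with finite coefficients. So $Q^\delta\to Q$ induces an equivalence of Thom spectra modulo $d$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:flat}
Let $X$ be a finite complex. A class $z\in\TMF_*(X)$ is torsion if and only if, for all sufficiently large $k$, we have $\Delta^{24k}z=[W,f]$ for a closed manifold $W$ whose string structure is flat.
\end{thm}

\begin{proof}
If $dz=0$, then $z$ is the Bockstein of a class $z'\in T_*(X;\Z/d)$. By Theorem~\ref{thm:main}, for all large $k$ the class $\Delta^{24k}z'$ lifts to $M_*(X;\Z/d)$. The lift comes from $M_n$ for some $n$, and hence from $M_n^\delta$ by Lemma~\ref{lem:transfer}. Its Bockstein is the bordism class of the required pair $(W,f)$.

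Conversely, a flat bundle has vanishing rational Pontryagin classes. So if the string structure on $W$ is flat and $\dim W>\dim X$, then $(W,f)$ is zero in $M_*X\otimes\Q=H_*(B\String\times X;\Q)$. Hence $[W,f]$ is torsion.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:flat}}\label{sec:app}

By the Thom isomorphism, $E_*M\cong E_*B\String$. The composite $B\String\to BU\six\to B\String$ of complexification and realification is multiplication by $2$. So for $p=3$ the module $E_*B\String$ is a retract of the even free module $E_*BU\six$. From now on let $p=2$.

Put $K=E/\fm$. For an H-space $B$ with $K_*B$ even, write $\mathsf G(B)$ for the group scheme $\Spec K_0B$. We write $+$ and $-$ for the operations of the formal group. By~\cite{AHS}, $\mathsf G(BU\six)$ is the group of cocycles $f(t,u,v)$, and $\mathsf G(BSU)$ is the group of normalized symmetric $2$-cocycles $g(t,u)$. The map between them is
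\[
\delta g(t,u,v)=\frac{g(t,v)\,g(u,v)}{g(t+u,v)}.
\]
We use the following results. Note that realification identifies the fibers $K(\Z,3)$ of $BU\six\to BSU$ and $B\String\to B\Spin$.

\begin{enumerate}
\item[(A1)] (Ando--Strickland~\cite{AS}.) The map $\delta$ identifies $\mathsf G(BSU)$ with the kernel of a faithfully flat homomorphism $e\colon\mathsf G(BU\six)\to\mathsf G(K(\Z,3))$. The target is the group of Weil pairings on $\widehat C$, a form of $\Z_2$. The reduction of $e(f)$ modulo $2$ is the pairing $f(t,t,u)/f(t,u,u)$ on $\widehat C[2]$.
\item[(A2)] (Kitchloo--Laures~\cite{KL}.) For $n=1,2$, the map $K(n)_*BSU\to K(n)_*B\Spin$ is surjective. The subgroup $\mathsf G(B\Spin)\subset\mathsf G(BSU)$ consists of the $g$ with $g(-t,-u)=g(t,u)$.
\item[(A3)] (\cite{KL,KLW}.) The homology $K_*B\String$ is even, and $\mathsf G(B\Spin)$ is the kernel of $\mathsf G(B\String)\to\mathsf G(K(\Z,3))$.
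\end{enumerate}

Let $A^\Sigma$ be the quotient of $E_0BU\six$ that classifies cocycles satisfying
\begin{equation}\label{eq:Sigma}
f(t,u,-t-u)=1.
\end{equation}
This is the condition defining Breen's $\Sigma$-structures~\cite{Breen}. It says that $f$ is trivial on the virtual bundle
\begin{equation}\label{eq:bundle}
(1-L_1)(1-L_2)(1-\bar L_1\bar L_2)=(1-L_1)(1-L_2)-(1-\bar L_1)(1-\bar L_2)
\end{equation}
over $(\CP^\infty)^2$. The realification of~\eqref{eq:bundle} is zero. Its lift to $B\String$ is null as well, since $(\CP^\infty)^2$ has no odd cohomology. Hence $E_0BU\six\to E_0B\String$ factors through~$A^\Sigma$.

\begin{lem}\label{lem:Sigma}
The map $A^\Sigma/\fm\to K_0B\String$ is an isomorphism.
\end{lem}

\begin{proof}
By (A1)--(A3), the homomorphism $\mathsf G(B\String)\to\mathsf G(BU\six)$ has trivial kernel. Since these are affine group schemes over a field, it is a closed immersion. It remains to show that a cocycle $f$ satisfying~\eqref{eq:Sigma} lies in $\mathsf G(B\String)$, and we may check this after a faithfully flat extension.

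For $t,u\in\widehat C[2]$, the cocycle identity gives $f(t,u,u)=f(t,u,t+u)f(t,t,u)$. So by~\eqref{eq:Sigma} and (A1), the pairing $e(f)$ is divisible by $2$. After a faithfully flat extension, choose a cocycle $f_1$ with $2e(f_1)=e(f)$. The cocycle $f_1(t,u,v)f_1(-t,-u,-v)$ has Weil pairing $e(f)$. It lies in $\mathsf G(B\String)$, since it is the pullback of $f_1$ along complexification. Dividing $f$ by it, we may assume that $e(f)=0$.

Then $f=\delta g$ by (A1). By~\eqref{eq:bundle}, condition~\eqref{eq:Sigma} becomes $g(t,u)=g(-t,-u)$. So $g\in\mathsf G(B\Spin)$ by (A2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Put $L_*=(E/2)_*B\String$, and consider the long exact sequence of multiplication by $u_1$ on $L_*$. Its third term $K_*B\String$ is even, and $L_0\to K_0B\String$ is surjective by Lemma~\ref{lem:Sigma}. So $u_1$ is injective on $L_0$ and bijective on $L_1$.

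The spectrum $(E/2)[u_1^{-1}]$ is a wedge of even suspensions of $K(1)$, and $K(\Z,3)$ is $K(1)$-acyclic. So (A2) shows that $L_1=L_1[u_1^{-1}]=0$, and that the map $\theta\colon A^\Sigma\to L_0$ becomes surjective when $u_1$ is inverted.

We claim that $\theta$ is already surjective. It suffices to show that its cokernel has no $u_1$-torsion. Suppose that $u_1\ell=\theta(a)$. By Lemma~\ref{lem:Sigma} we can write $a=u_1a'+2a''$. Then $u_1\ell=u_1\theta(a')$, and so $\ell=\theta(a')$. This proves the claim.

Thus $E_0B\String\to L_0$ is surjective and $L_1=0$. The long exact sequence of multiplication by $2$ shows that $2$ is injective on $E_0B\String$ and bijective on $E_1B\String$. The latter group is rationally trivial, so it vanishes. Hence $E_*M$ is even and $(2,u_1)$ is a regular sequence on it.

By Landweber's theorem~\cite{Landweber}, the module $E_0E\otimes_{E_0}E_0M$ is flat over $E_0$ through the remaining unit map of $E_0E$. The comodule structure on $E_0M$ identifies this module with the base change of $E_0M$ along that same unit map, which is faithfully flat. Therefore $E_0M$ is flat.
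\end{proof}

\end{document}
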